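\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Om}{\Omega}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}

\begin{document}

\title{The infinite wedge and perfect measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A determinantal measure can be written as a matrix element in an infinite
wedge space. Okounkov \cite{Ok} used this, together with Kerov's
$\mathfrak{sl}(2)$ operators, to compute the correlation functions of the
$z$-measures. We consider the opposite question, raised by G.~Olshanski
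\cite{O3}: when can the wedge space and the kernel be recovered from the
measure? The measures for which his recipe does this are called
\emph{perfect}. Our main result, Theorem~\ref{Tperf}, describes all of them.
They are the quasi-invariant determinantal measures which have a totally
nonnegative kernel $K$ with $\rk(K-K^2)\le 1$.

There are three applications. We prove that the extended gamma kernel of
Borodin and Olshanski, and its analog for any essentially self-adjoint Jacobi
operator, describes a Markov process (Theorem~\ref{Tmark}). We decide when two
measures with totally nonnegative projection kernels are singular, by an exact
formula for their Hellinger integral (Theorem~\ref{Thell}). And we show that
free fermions on a lattice or on a line are number rigid in an arbitrary
potential (Theorems~\ref{Trig} and~\ref{Tcont}).

\subsection{}

Perfectness was proved in \cite{O3} for orthogonal polynomial ensembles and
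for some of their limits, of discrete sine, Hermite, Laguerre, and Jacobi
type. For some of these measures, this settled the problem of equivalence and
singularity posed in \cite{O2}. Rigidity was proved by Ghosh \cite{G} for the
sine kernel and by Bufetov \cite{B} for the Airy, Bessel, and gamma kernels.
These proofs depend on formulas or decay estimates for the kernel. Ours use
only signs.

The gamma kernel \cite{BO1} describes the $z$-measures in the limit $\xi\to1$.
Its time-dependent extension was obtained in \cite{BO2} as a limit of Markov
processes, but the Markov property need not survive a limit. For the other
limit studied there, the Whittaker kernel, this property was established in
\cite{BO3}. For the continuous sine, Airy, and Bessel kernels see
\cite{Sp,KT}. Markov dynamics preserving the gamma measure were built from
Dirichlet forms in \cite{LO}, without a formula for their space-time
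correlations. To my knowledge, the question for the extended gamma kernel has
remained open.

\subsection{}

Several ingredients are borrowed. The use of the wedge space, Wick's theorem,
and Kerov's operators follows \cite{Ok}. The idea of deducing a dichotomy from
perfectness is from \cite{O3}. The variance test for rigidity is due to Ghosh
and Peres \cite{GP}. Conditioning in the exterior algebra is taken from
\cite{Ly}, and the martingale of conditional kernels from \cite{BQS}. Four
traces like those of Section~\ref{scross} appear in the work of Fagotti and
Calabrese \cite{FC} on the entropy of two intervals. The main new step is the
inequality of Section~\ref{scross} and its use in Section~\ref{srig}.

\section{Determinantal measures, Jacobi operators, and perfectness}

\subsection{Determinantal measures}

Let $\X$ be $\Z+\frac12$ or any interval in it. By a \emph{kernel} we mean a
real symmetric operator $K$ on $\ell^2(\X)$ with $0\le K\le1$. Its compression
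to $I\subset\X$ is denoted by $K_I$. The measure $M_K$ on configurations
$X\subset\X$ is defined by
$$
M_K(\{X\supset S\})=\det K_S\,,\qquad |S|<\infty\,.
$$
A measure is \emph{rigid} if, for every finite $I$, the number $|X\cap I|$ is
almost surely a function of $X\setminus I$. It is \emph{quasi-invariant} if
finitary permutations of $\X$ preserve its null sets.

\subsection{The infinite wedge space}\label{swedge}

We recall some standard facts, see \cite{PS,O3}. Let $\psi_x,\psi_x^*$ be the
fermionic creation and annihilation operators. Put
$\psi(f)=\sum f(x)\psi_x$ and $n_x=\psi_x\psi_x^*$, and let $\A$ be the unital
algebra generated by all $\psi_x\psi_y^*$. The \emph{quasifree state}
$\omega_K$ is given by
$$
\omega_K(\psi_{x_1}\cdots\psi_{x_k}\psi^*_{y_k}\cdots\psi^*_{y_1})
=\det\big[K(x_i,y_j)\big]\,,
$$
and vanishes on monomials with unequal numbers of $\psi$ and $\psi^*$. The
joint distribution of the $n_x$ in this state is $M_K$.

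For a kernel $Q$ on a finite set $I$, the state $\omega_Q$ has the density
matrix
\begin{equation}\label{rho}
\rho_Q=\det(1-Q)\;\Lambda\big(Q(1-Q)^{-1}\big)
\end{equation}
on the exterior algebra $\Lambda\C^I$. This is a polynomial in $Q$. The
variance of the number of particles is $\tr(Q-Q^2)$. If $Q$ is a projection,
then $\rho_Q$ is the projection onto the decomposable vector which represents
the range of $Q$. Every $Q$ is a corner of the projection
\begin{equation}\label{hat}
\widehat Q=\begin{pmatrix} Q&\sqrt{Q-Q^2}\\ \sqrt{Q-Q^2}&1-Q\end{pmatrix}.
\end{equation}

For a projection $K$ on $\ell^2(\X)$, the wedge space $\Lambda(K)$ is
generated by a unit vector $\Om$ such that $\psi(f)\Om=0$ if $Kf=f$, and
$\psi(f)^*\Om=0$ if $Kf=0$. The vector $\Om$ gives the state $\omega_K$. The
fermionic operators act irreducibly on $\Lambda(K)$, and $\A$ acts irreducibly
on the subspace $\Lambda_0(K)$ of charge zero. Bounded Borel functions of $X$
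act as functions of the commuting operators $n_x$. The map $f\mapsto f\Om$
identifies $L^2(M_K)$ with a closed subspace
$$
\cL\subset\Lambda_0(K)\,.
$$

\subsection{Total nonnegativity}

For a finite interval $I$, the space $\Lambda\C^I$ has the basis
$$
\delta_S=v_{s_1}\wedge\dots\wedge v_{s_k}\,,\qquad
S=\{s_1>\dots>s_k\}\subset I\,.
$$
Let $e^I_{S,T}$ be the matrix unit which takes $\delta_T$ to $\delta_S$. The
matrix units with $|S|=|T|$ span $\A$, and we use no others. If $I\subset I'$
are intervals, then
\begin{equation}\label{incl}
e^I_{S,T}=\sum_{Y\subset I'\setminus I}e^{I'}_{S\cup Y,\,T\cup Y}\,,
\end{equation}
with no signs. We call $K$ \emph{totally nonnegative} if
$$
\omega_K(e^I_{S,T})\ge0\quad\text{for all } I,S,T\,.
$$
When $1-K_I$ is invertible, the condition for $I$ says that all minors of
$K_I(1-K_I)^{-1}$ are nonnegative. A projection onto a finite-dimensional
subspace with nonnegative Pl\"ucker coordinates is totally nonnegative. So is
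any entrywise limit of totally nonnegative kernels.

\subsection{Jacobi operators and Kerov's operators}\label{sjac}

By a \emph{Jacobi operator} we mean an operator
$$
J\,v_x=b_x\,v_x-a_{x+\frac12}\,v_{x+1}-a_{x-\frac12}\,v_{x-1}\,,
\qquad a_k>0\,,\quad b_x\in\R\,,
$$
which is essentially self-adjoint on finitely supported vectors. Its
\emph{Fermi projection} is $K=\one_{(-\infty,0)}(J)$. The operator $J$ acts on
$\Lambda(K)$ as an operator $H\ge0$ with
$$
H\Om=0\,,\qquad e^{itH}\psi(f)e^{-itH}=\psi(e^{itJ}f)\,.
$$
We claim that any two matrix units $e,e'$ satisfy
\begin{equation}\label{pos}
\big(e^{-tH}e\,\Om,\,e'\Om\big)\ge0\,,\qquad t\ge0\,.
\end{equation}
In particular, Fermi projections are totally nonnegative.

If $\X$ is finite, then $\Lambda_0(K)=\Lambda^k\C^\X$ with $k=\rk K$. The
off-diagonal entries of $H$ in the basis $\delta_S$ are nonpositive, and they
connect all basis vectors. So $e^{-tH}$ has nonnegative entries, and $\Om$ may
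be taken positive by the Perron--Frobenius theorem. This gives \eqref{pos}.

In general, Wick's theorem makes the left side of \eqref{pos} a polynomial in
finitely many entries of $K$, $e^{-t|J|}K$, and $e^{-t|J|}(1-K)$. Finite
truncations of $J$ converge to $J$ in the strong resolvent sense, so these
entries converge if $0$ is not an eigenvalue \cite[Section VIII.7]{RS}.
Otherwise, replace $J$ by $J+\epsilon$, where $-\epsilon$ is not an
eigenvalue, and let $\epsilon\downarrow0$.

The main example comes from $\mathfrak{sl}(2)$. Let $z'=\bar z\notin\Z$, or
let $z,z'$ lie strictly between two consecutive integers. In an orthonormal
basis, the module of \cite{Ok} which underlies Kerov's operators is
$$
Uv_x=\sqrt{(z+x+\tfrac12)(z'+x+\tfrac12)}\;v_{x+1}\,,\quad
Lv_x=(2x+z+z')\,v_x\,,\quad D=U^*\,.
$$
For $0<\xi\le1$, Carleman's criterion shows that
\begin{equation}\label{Jxi}
J_\xi=\tfrac{1+\xi}2\,L-\sqrt\xi\,(U+D)-\tfrac{1-\xi}2\,(z+z')
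\end{equation}
is a Jacobi operator. For $\xi<1$ its Fermi projection is the hypergeometric
kernel of the $z$-measure. At $\xi=1$ we get the nilpotent element $L-U-D$ of
$\mathfrak{sl}(2)$. It has continuous spectrum, and its Fermi projection is
the gamma kernel \cite{BO2,O1}.

\subsection{Perfect measures}\label{sperf}

Let $\nu$ be quasi-invariant, and regard $f\in L^2(\nu)$ as the half-density
$f\sqrt{d\nu}$. Let $e^I_{S,T}$ act by restricting a half-density to
$\{X\cap I=T\}$ and then transporting it by the map which replaces $T$ with
$S$. By \eqref{incl}, this is a $*$-representation of $\A$.

A probability measure $M\ll\nu$ gives the unit vector $\sqrt{dM}$, and hence a
state $\tau_M$ on $\A$. Let $m$ be the distribution of $Y=X\setminus I$, and
let $p_Y(S)$ be the conditional probability that $X\cap I=S$. Then
\begin{equation}\label{tau}
\tau_M(e^I_{S,T})=\int\sqrt{p_Y(S)\,p_Y(T)}\;dm(Y)\,.
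\end{equation}
This does not depend on $\nu$, and every $M$ is dominated by some
quasi-invariant $\nu$.

Following \cite{O3}, a quasi-invariant $M$ is called \emph{perfect} if
$\tau_M$ is quasifree, that is, $\tau_M=\omega_K$ on $\A$ for some $K$. Then
$M=M_K$, and $K$ is called the \emph{canonical kernel} of $M$. By \eqref{tau},
it is automatically real and totally nonnegative.

\section{Total nonnegativity and perfect measures}

Until the end of the proof of formula \eqref{key} below, $K$ is a totally
nonnegative kernel with $\rk(K-K^2)\le1$. We turn it into a projection by
adding one site $*$ to $\X$. If $K$ is a projection already, extend it by
zero. Otherwise $K-K^2=\theta(1-\theta)\,ww^t$, where $\|w\|=1$ and
$Kw=\theta w$, and we put
$$
K(x,*)=\sqrt{\theta(1-\theta)}\;w(x)\,,\qquad K(*,*)=1-\theta\,.
$$
Intervals are always subsets of $\X$, while complements are taken in
$\X\cup\{*\}$. For disjoint sets $A,B$ put
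$$
\mu(A,B)=\sum_{x\in A,\;y\in B}K(x,y)^2\,.
$$
Since $K$ is now a projection,
\begin{equation}\label{row}
\mu(\{x\},\{x\}^c)=K(x,x)-K(x,x)^2\le\tfrac14\,.
\end{equation}

\subsection{A crossing inequality}\label{scross}

We begin with an estimate which does not use positivity. Let $Q$ be a kernel
on a finite set $A\sqcup C$, and let $q$ be the sum of $Q(x,y)^2$ over
$A\times C$. Let $\alpha$ be the operator $(-1)^{|S\cap A|}$ on the exterior
algebra. Then
\begin{equation}\label{par}
\tr(\alpha\rho_Q\alpha\rho_Q)\le e^{-4q}\,\tr\rho_Q^2\,.
\end{equation}

Indeed, $\alpha\rho_Q\alpha=\rho_{Q'}$, where $Q'$ is $Q$ with the signs of
the off-diagonal blocks reversed. Put $R=1-2Q$ and $R'=1-2Q'$. From
\eqref{rho},
$$
\tr(\rho_Q\rho_{Q'})=\det\big((1-Q)(1-Q')+QQ'\big)=\det\frac{1+RR'}2\,.
$$
Put $N=(1+R^2)^{-1/2}$, $N'=(1+R'^2)^{-1/2}$, and
$$
c=N(1+RR')N'\,,\qquad s=N(R-R')N'\,.
$$
Multiplying out gives $c^tc+s^ts=1$. Since $R$ and $R'$ are conjugate, the
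ratio of the two traces in \eqref{par} is $\det c$. Since $N,N'\ge2^{-1/2}$,
the Hilbert--Schmidt norm of $s$ satisfies
$\|s\|_2^2\ge\frac14\|R-R'\|_2^2=8q$. Therefore
$(\det c)^2=\det(1-s^ts)\le e^{-8q}$, which proves \eqref{par}.

Now let a finite interval $I$ be cut into three consecutive intervals
$A,B,C$, listed from right to left. Let $\Phi$ be a real unit decomposable
vector representing the projection $\widehat{K_I}$ of \eqref{hat}, which lives
on $I$ and a second copy $\tilde I$ of it. The sum of squares of the entries
of $\widehat{K_I}$ over $B\times\tilde I$ is
$$
\tr\one_B(K_I-K_I^2)=\mu(B,I^c)\,.
$$
Denote by $\Phi(a,b,c,d)$ the coefficient of
$\delta_a\wedge\delta_b\wedge\delta_c\wedge\delta_d$, where $a,b,c,d$ are
subsets of $A,B,C,\tilde I$. Total nonnegativity gives
\begin{equation}\label{sumd}
\sum_d\Phi(a,b,c,d)\,\Phi(a',b,c',d)\ge0\,.
\end{equation}

Moving $\delta_c$ past $\delta_b$, we form the matrix
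$$
F_{(a,c),(b,d)}=(-1)^{|b||c|}\,\Phi(a,b,c,d)\,.
$$
Then $FF^t$ and $F^tF$ are the density matrices of the compressions of
$\widehat{K_I}$ to $A\cup C$ and to $B\cup\tilde I$. Put $\alpha=(-1)^{|a|}$,
$\beta=(-1)^{|b|}$, and
$$
Z_{ij}=\tr\big(\alpha^iF\beta^jF^t\big)^2\,,\qquad i,j\in\{0,1\}\,.
$$
Applying \eqref{par} to $FF^t$ and to $F^tF$, we get
\begin{equation}\label{Z1}
Z_{10}\le e^{-4\mu(A,C)}Z_{00}\,,\qquad
Z_{01}\le e^{-4\mu(B,I^c)}Z_{00}\,.
\end{equation}
The matrix $F\beta F^t$ is symmetric, so $|Z_{11}|\le Z_{01}$ by the
Cauchy--Schwarz inequality.

On the other hand, $Z_{ij}$ is the sum of the terms
$$
(-1)^{uv+iu+jv}\,
\Phi(a,b,c,d)\,\Phi(a',b,c',d)\,\Phi(a,b',c,d')\,\Phi(a',b',c',d')\,,
$$
where $u=|a|+|a'|$ and $v=|b|+|b'|$. Here we used that $\Phi$ is homogeneous,
so that $|c|+|c'|\equiv u\pmod 2$ in every nonzero term. In the combination
$Z_{00}-Z_{10}-Z_{01}+Z_{11}$ only the terms with $u$ and $v$ odd survive, and
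each has the coefficient $-4$. Summing over $d$ and $d'$ by \eqref{sumd}, we
see that this combination is at most $0$. Hence
$Z_{00}\le Z_{10}+2Z_{01}$. As $Z_{00}>0$, \eqref{Z1} yields the following

\begin{Lemma}\label{Lcross}
If a finite interval $I$ is cut into consecutive intervals $A,B,C$, then
\begin{equation}\label{cross}
e^{-4\mu(A,C)}+2\,e^{-4\mu(B,I^c)}\ge1\,.
\end{equation}
In particular, at least one of $\mu(A,C)$ and $\mu(B,I^c)$ is at most
$\kappa=\frac14\log3$.
\end{Lemma}

\subsection{Rigidity}\label{srig}

For a finitely supported function $f$ on $\X\cup\{*\}$, the variance of
$\sum_{x\in X}f(x)$ is
$$
\E(f)=\tfrac12\sum_{x,y}K(x,y)^2\,\big(f(x)-f(y)\big)^2\,.
$$
On the indicators of finite intervals $I\subset I'$, the corresponding
bilinear form takes the value
$$
\gamma(I,I')=\mu(I,I'^c)\,.
$$
We claim that there is an interval $I''$ with $I\subset I''\subset I'$ and
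\begin{equation}\label{bis}
\max\big(\gamma(I,I''),\,\gamma(I'',I')\big)\le\gamma(I,I')+\tfrac65\,.
\end{equation}

Cut the part of $I'$ to the right of $I$ into an interval $B$ adjacent to $I$
and the remainder $C$. Choose the shortest $B$ for which $\mu(I,C)\le\kappa$.
If $B$ is not empty, let $B_0$ be $B$ without its last site. By minimality,
Lemma~\ref{Lcross} applied to $I$, $B_0$, and the new remainder gives
$\mu(B_0,I'^c)\le\kappa$. So \eqref{row} shows that in all cases
$$
\mu(I,C)\le\kappa\,,\qquad\mu(B,I'^c)\le\kappa+\tfrac14<\tfrac35\,.
$$
Do the same on the left, and let $I''$ be the union of $I$ and the two
intervals $B$. Then \eqref{bis} follows from
\begin{align*}
\gamma(I,I'')&=\gamma(I,I')+\mu(I,\,I'\setminus I'')\,,\\
\gamma(I'',I')&=\gamma(I,I')+\mu(I''\setminus I,\,I'^c)\,.
\end{align*}

Fix $I$. As $I'$ increases to $\X$, the number $\gamma(I,I')$ tends to
$\mu(I,\{*\})\le\frac14$, so we can choose $I'$ with $\gamma(I,I')\le1$. Apply
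\eqref{bis} to the pair $I\subset I'$, then to the two resulting pairs, and so
on. After $n$ rounds we have intervals, not necessarily distinct,
$$
I=I_0\subset I_1\subset\dots\subset I_N=I'\,,\qquad N=2^n\,,
$$
such that $\gamma(I_{j2^p},I_{(j+1)2^p})\le1+\frac65(n-p)$ for all $j$ and $p$.
For $k<l$, the segment $[k,l]$ contains a segment $[j2^p,(j+1)2^p]$ with
$2^p>(l-k)/4$. By monotonicity of $\mu$,
$$
\gamma(I_k,I_l)\le1+\frac65\Big(2+\log_2\frac N{l-k}\Big)\,.
$$
Also $\gamma(I_k,I_k)\le|I'|/4$ and
$\frac2N\sum_{r=1}^N\log_2\frac Nr<3$. Hence the function
$f_I=\frac1N\sum_{k=1}^N\one_{I_k}$ equals $1$ on $I$ and satisfies
$$
\E(f_I)\le7+\frac{|I'|}{4N}\le8
$$
if $n$ is large enough.

Now let $I$ increase to $\X$. The functions $f_I+\one_{\{*\}}$ have bounded
$\E$ and are eventually equal to $1$ on any given finite set. Their
differences $f(x)-f(y)$ therefore tend weakly to zero in the $\ell^2$ space
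with weights $K(x,y)^2$. By Mazur's lemma, convex combinations of any tail of
this sequence come arbitrarily close to zero in norm.

So for every finite set $W$ there are finitely supported functions $f$ with
$f=1$ on $W$ and $\E(f)$ arbitrarily small. As in \cite{GP}, this makes
$|X\cap W|$ an $L^2$ limit of the random variables
$$
\sum_xf(x)K(x,x)-\sum_{x\in X\setminus W}f(x)\,.
$$
Thus the measure on $\X\cup\{*\}$ is rigid. If $K$ was a projection from the
start, the site $*$ is always empty, and we have proved

\begin{Theorem}\label{Trig}
The measure $M_K$ is rigid for every totally nonnegative projection $K$. In
particular, this holds for the Fermi projection of every Jacobi operator.
\end{Theorem}

\subsection{Conditional states}

Fix a finite interval $I$ and finite intervals $I_n\supset I$ increasing to
$\X$. For $Y\subset\X\setminus I$, let $\pi_n$ be the indicator of the event
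that $X$ agrees with $Y$ on $I_n\setminus I$. It is a product of factors $n_x$
and $1-n_x$. For $m$-almost every $Y$, consider the states
$$
\omega_{Y,n}(h)=\omega_K(\pi_nh)\big/\omega_K(\pi_n)
$$
on the fermionic algebra of the finite set $I\cup\{*\}$.

These states are quasifree. Indeed, by \eqref{hat} the restriction of
$\omega_K$ to $I_n\cup\{*\}$ is given by a decomposable vector $\Phi$. The
state $\omega_{Y,n}$ is given by a multiple of $\pi_n\Phi$, which is again
decomposable because $\psi_x$ and $\psi_x^*$ preserve decomposability.
Moreover, $\omega_{Y,n}(e^I_{S,T})\ge0$, since $\pi_ne^I_{S,T}$ is a matrix
unit for $I_n$.

The states $\omega_{Y,n}$ form a bounded martingale in a finite-dimensional
space. So they converge almost surely to a quasifree state $\omega_Y$, with
some kernel $Q$, whose diagonal is the conditional distribution given $Y$. By
rigidity, the number of particles in $I\cup\{*\}$ has conditional variance
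zero. This means that $\tr(Q-Q^2)=0$, so $Q$ is a projection.

Thus $\omega_Y$ is given by a homogeneous vector $\Phi_0+\Phi_1\wedge v_*$,
where $\Phi_0,\Phi_1\in\Lambda\R^I$ have different degrees. For each $k$, the
matrix $\omega_Y(e^I_{S,T})$ with $|S|=|T|=k$ therefore has rank at most one.
It is symmetric, its entries are nonnegative, and its diagonal entries are
$p_Y(S)$. So its entries are $\sqrt{p_Y(S)p_Y(T)}$. For every function $g$ of
finitely many sites of $\X\setminus I$, we conclude that
\begin{equation}\label{key}
\omega_K\big(g\,e^I_{S,T}\big)=\int g(Y)\sqrt{p_Y(S)\,p_Y(T)}\;dm(Y)\,.
\end{equation}
With $g=1$ this says $\tau_{M_K}=\omega_K$, which is the ``if'' part of the
following

\begin{Theorem}\label{Tperf}
A quasi-invariant probability measure $M$ is perfect if and only if $M=M_K$
for a totally nonnegative kernel $K$ with $\rk(K-K^2)\le1$. In this case $K$
is the canonical kernel of $M$.
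\end{Theorem}

For the converse, suppose that $\tau_M=\omega_K$. We saw in
Section~\ref{sperf} that $K$ is totally nonnegative. The cyclic representation
of $\A$ attached to $\tau_M$ acts on $L^2(M)$. Its commutant lies in
$L^\infty(M)$, and so contains no nonzero nilpotents. Assuming
$\rk(K-K^2)\ge2$, we shall produce one.

The same representation acts on the closure $V$ of $\A\Om$ in
$\Lambda(\widehat K)$. Write $\tilde\psi$ for the operators of the second copy
of $\X$. For small $\epsilon$, the spectral subspace of $K$ for
$[\epsilon,1-\epsilon]$ contains real orthonormal vectors $f,g$. The range and
the null space of $\widehat K$ consist of the vectors
$(\sqrt K\,u,\sqrt{1-K}\,u)$ and $(\sqrt{1-K}\,u,-\sqrt K\,u)$, respectively.
Hence there are $f_1,g_1\in\ell^2(\X)$ with
$$
\tilde\psi(f)\Om=-\psi(f_1)\Om\,,\qquad\tilde\psi(g)^*\Om=\psi(g_1)^*\Om\,.
$$
The operator $h=\tilde\psi(f)\tilde\psi(g)^*$ commutes with $\A$, and
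$h\Om=\psi(g_1)^*\psi(f_1)\Om$ lies in $V$. So $h$ preserves $V$. Finally,
$h^2=0$, while by Wick's theorem
$$
\|h\Om\|^2=(Kf,f)\,\big((1-K)g,g\big)+(Kf,g)^2>0\,.
$$
This contradiction finishes the proof.

\subsection{Equivalence and singularity}

Let $K,K'$ be two projections. We use the following classical result
\cite{SS,PS}. The representations $\Lambda(K)$ and $\Lambda(K')$ are
equivalent if and only if $K-K'$ is Hilbert--Schmidt. In that case the second
vacuum $\Om'$ is a vector in $\Lambda(K)$ of charge
$$
\operatorname{ind}(K',K)=\dim\ker(K'-K-1)-\dim\ker(K'-K+1)\,,
$$
and $|(\Om,\Om')|$ equals
$$
\Delta(K,K')=\det\big(1-(K-K')^2\big)^{1/4}\,.
$$
Put $\Delta=0$ if $K-K'$ is not Hilbert--Schmidt.

Two vector states of one irreducible representation, with overlap $t$, are at
distance $2\sqrt{1-t^2}$. Inequivalent pure states are at distance $2$.
Therefore
\begin{equation}\label{dist}
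\|\omega_K-\omega_{K'}\|=2\sqrt{1-\Delta(K,K')^2}\,.
\end{equation}
Both states are invariant under $\psi_x\mapsto e^{i\phi}\psi_x$. Averaging
over $\phi$ shows that their restrictions to $\A$ are at the same distance.

Now let $K,K'$ be totally nonnegative. Choose a quasi-invariant $\nu$ which
dominates $M=M_K$ and $M'=M_{K'}$. Let $V,V'\subset L^2(\nu)$ be the closed
$\A$-modules generated by $\sqrt{dM}$ and $\sqrt{dM'}$. By \eqref{key} they
are isomorphic to $\Lambda_0(K)$ and $\Lambda_0(K')$, hence irreducible.

The projections onto $V$ and $V'$ commute with all $n_x$, so they are
multiplications by indicator functions. By irreducibility, either $V=V'$, or
these indicators have disjoint supports. In the second case $V$ and $V'$ are
inequivalent, because the $n_x$ have mutually singular joint spectral measures
on them. In both cases the distance between the two states is
$2\sqrt{1-t^2}$ with $t=(\sqrt{dM},\sqrt{dM'})$. Comparing with \eqref{dist},
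we obtain the first part of

\begin{Theorem}\label{Thell}
For any totally nonnegative projections $K,K'$,
\begin{equation}\label{hell}
\int\sqrt{dM_K\,dM_{K'}}=\det\big(1-(K-K')^2\big)^{1/4}\,,
\end{equation}
where the right side is $0$ if $K-K'$ is not Hilbert--Schmidt. Suppose that
both measures are quasi-invariant. Then they are equivalent if $K-K'$ is
Hilbert--Schmidt and $\operatorname{ind}(K',K)=0$, and are mutually singular
otherwise.
\end{Theorem}

For the second part, quasi-invariance gives $V=L^2(M)$ and $V'=L^2(M')$ as
spaces of half-densities. If $K-K'$ is Hilbert--Schmidt of index zero, then
$\Om'\in\Lambda_0(K)$. So $V$ and $V'$ are equivalent, hence equal. In all
other cases the right side of \eqref{hell} vanishes.

\subsection{The Markov property}

Let $K$ be the Fermi projection of a Jacobi operator $J$, and let $M=M_K$. We
shall prove that
\begin{equation}\label{cyc}
\cL=\Lambda_0(K)\,.
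\end{equation}

First we describe $\cL^\perp$. In the wedge space, \eqref{key} extends to all
bounded Borel functions $g(Y)$. Given $e=e^I_{S,T}$, let $\chi(Y)$ be the
indicator of $\{p_Y(S)=0\}$. Define
$$
f(X)=\sqrt{p_Y(T)/p_Y(S)}\quad\text{if $X\cap I=S$ and $p_Y(S)>0$}\,,
$$
and $f(X)=0$ otherwise. By \eqref{key}, the three numbers
$$
\|(1-\chi)e\,\Om\|^2\,,\qquad\|f\Om\|^2\,,\qquad
\big((1-\chi)e\,\Om,\,f\Om\big)
$$
are all equal to $\int(1-\chi)\,p_Y(T)\,dm$. For the last one, truncate $f$
and pass to the limit. Hence $(1-\chi)e\,\Om=f\Om\in\cL$. The remaining part
$$
\eta=\chi\,e\,\Om
$$
is carried by the $M$-null set $\{X\cap I=S,\ p_Y(S)=0\}$, so it is orthogonal
to $\cL$. The vectors $e\,\Om$ span a dense subspace of $\Lambda_0(K)$.
Therefore the vectors $\eta$ span a dense subspace of $\cL^\perp$.

Next, let $0\le g\le1$ be a Borel function of $X$. Approximating $g$ and
$\chi$ by nonnegative functions of finitely many sites, we get from
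\eqref{pos} that
$$
\big(e^{-tH}g\,\Om,\,\eta\big)\ge0\,,\qquad
\big(e^{-tH}(1-g)\,\Om,\,\eta\big)\ge0\,.
$$
These two numbers add up to $(\Om,\eta)=0$, so both vanish. Thus $\cL$ is
invariant under the self-adjoint operators $e^{-tH}$, and hence under
$e^{itH}$.

It follows that $\cL$ is invariant under
$$
\frac{d}{dt}\Big|_{t=0}e^{itH}n_xe^{-itH}
=i\,\psi(Jv_x)\,\psi_x^*-i\,\psi_x\,\psi(Jv_x)^*\,.
$$
Multiply this by $n_{x\pm1}$ on the left and by $1-n_{x\pm1}$ on the right.
What remains is a nonzero multiple of $\psi_{x\pm1}\psi_x^*$. These operators
and the $n_x$ generate $\A$, which acts irreducibly on $\Lambda_0(K)$. This
proves \eqref{cyc}.

By \eqref{cyc}, the distribution of the $n_x$ in any unit vector of
$\Lambda_0(K)$ is absolutely continuous with respect to $M$. For a permutation
$\sigma$ of $I$, their distribution in the vector $\sum_Se^I_{\sigma S,S}\Om$
is $\sigma M$. So $M$ is quasi-invariant, and it is perfect by
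Theorem~\ref{Tperf}.

Also by \eqref{cyc}, $e^{-tH}$ is a self-adjoint semigroup on $L^2(M)$. It
fixes $1$, and it preserves positivity by \eqref{pos}. It therefore defines a
stationary reversible Markov process $X_t$. For $t_1\le\dots\le t_k$, the
probability that $x_i\in X_{t_i}$ for all $i$ is
$$
\big(n_{x_1}e^{-(t_2-t_1)H}n_{x_2}\cdots
e^{-(t_k-t_{k-1})H}n_{x_k}\Om,\,\Om\big)\,.
$$
Evaluating this by Wick's theorem, we arrive at

\begin{Theorem}\label{Tmark}
Let $K$ be the Fermi projection of a Jacobi operator $J$. Then $M_K$ is
quasi-invariant and perfect, and $L^2(M_K)=\Lambda_0(K)$. The determinantal
process with the space-time kernel
\begin{equation}\label{ext}
K(s,x;t,y)=
\begin{cases}
\big(e^{-(t-s)|J|}K\big)(x,y)\,,&s\le t\,,\\
-\big(e^{-(s-t)|J|}(1-K)\big)(x,y)\,,&s>t\,,
\end{cases}
\end{equation}
is a stationary reversible Markov process with semigroup $e^{-tH}$.
\end{Theorem}

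In particular, the second part of Theorem~\ref{Thell} applies to any two
Jacobi operators on $\X$.

For $J=J_\xi$ with $\xi<1$, the kernel \eqref{ext} is, up to transposition and
a rescaling of time by $1-\xi$, the extended hypergeometric kernel of
\cite{BO2}. The extended gamma kernel is its limit as $\xi\to1$. By strong
resolvent convergence, this limit is \eqref{ext} with $J=L-U-D$. So the gamma
measure is perfect, and \emph{the extended gamma kernel describes a Markov
process}. Its generator is the action of Kerov's operator $U+D-L$ on the wedge
space, normalized to annihilate $\Om$.

\subsection{Remarks}

\subsubsection{Jump rates}

Let $\sigma_k$ be the transposition of the sites $k\pm\frac12$. If $f$ depends
on finitely many sites, then $Hf\Om=[H,f]\Om$. Under \eqref{cyc}, the algebra
$\A$ acts as in Section~\ref{sperf}, and so
$$
-Hf(X)=\sum_ka_k\sqrt{\frac{d\sigma_kM}{dM}(X)}\;
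\big(f(\sigma_kX)-f(X)\big)\,.
$$
For the gamma measure these Radon--Nikodym derivatives were computed in
\cite{O2}.

\subsubsection{The role of the signs}

Replacing $K(x,y)$ by $(-1)^{x-y}K(x,y)$ does not change the measure, although
it usually changes $K$ by a noncompact operator. So Theorem~\ref{Thell} is
false without a condition on signs. We do not have a criterion of equivalence
for arbitrary kernels.

\subsection{Continuous analogs}

The proof of rigidity carries over to the real line. Call a subspace of
$L^2(\R)$ \emph{nonnegative} if it has a real basis $\phi_1,\dots,\phi_k$ with
$\det[\phi_i(x_j)]\ge0$ for almost all $x_1>\dots>x_k$. For a projection $K$
on $L^2(\R)$, put $\mu(A,B)=\|\one_AK\one_B\|_2^2$.

The projection onto a nonnegative subspace satisfies \eqref{cross}. To see
this, project the subspace onto the step functions of a finite partition
compatible with $A,B,C$. The Pl\"ucker coordinates of the result are positive
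multiples of integrals of $\det[\phi_i(x_j)]$ over products of cells. Hence
Lemma~\ref{Lcross} applies, and we pass to the limit over finer partitions of
longer intervals. The Hilbert--Schmidt norm is lower semicontinuous under
strong convergence, so \eqref{cross} is preserved by this and all further
strong limits.

Suppose that a projection $K$ satisfies \eqref{cross} and is locally of trace
class. Choose a locally finite partition of $\R$ into bounded intervals, on
each of which $K$ has trace at most $\frac14$, and regard these intervals as
sites. The bound \eqref{row} holds for them, and the variance of the linear
statistic of a step function is $\E(f)$ with the weights $\mu$. Nothing else
was used in Section~\ref{srig}, so the determinantal process of $K$ is rigid.

Finally, consider an essentially self-adjoint Schr\"odinger operator. By
Sturm's theorem, the first $k$ eigenfunctions of its Dirichlet restriction to
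$[-n,n]$ span a nonnegative subspace. These restrictions converge to the
operator in the strong resolvent sense. Passing to the limit as in
Section~\ref{sjac}, we obtain

\begin{Theorem}\label{Tcont}
Let $V$ be a real continuous function such that $-d^2/dx^2+V$ is essentially
self-adjoint on $C_c^\infty(\R)$. Let $K$ be its spectral projection for
$(-\infty,E)$, and suppose that $K$ is locally of trace class, so that it
defines a determinantal process. Then the number of particles in any bounded
Borel set is almost surely determined by the configuration outside it.
\end{Theorem}

The cases $V=0$ and $V=x$ are the sine and Airy processes of \cite{G,B}. The
hypotheses hold whenever $V$ is continuous and bounded below. This includes
all continuous periodic and almost periodic potentials, at every energy $E$.

\begin{thebibliography}{99}

\bibitem{BO1} A.~Borodin and G.~Olshanski,
\emph{Random partitions and the gamma kernel},
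Adv.\ Math.\ \textbf{194} (2005).

\bibitem{BO2} A.~Borodin and G.~Olshanski,
\emph{Markov processes on partitions},
Probab.\ Theory Related Fields \textbf{135} (2006).

\bibitem{BO3} A.~Borodin and G.~Olshanski,
\emph{Markov dynamics on the Thoma cone: a model of time-dependent
determinantal processes with infinitely many particles},
Electron.\ J.\ Probab.\ \textbf{18} (2013).

\bibitem{B} A.~Bufetov,
\emph{Rigidity of determinantal point processes with the Airy, the Bessel and
the Gamma kernel}, Bull.\ Math.\ Sci.\ \textbf{6} (2016).

\bibitem{BQS} A.~Bufetov, Y.~Qiu, and A.~Shamov,
\emph{Kernels of conditional determinantal measures and the Lyons--Peres
completeness conjecture}, J.\ Eur.\ Math.\ Soc.\ \textbf{23} (2021).

\bibitem{FC} M.~Fagotti and P.~Calabrese,
\emph{Entanglement entropy of two disjoint blocks in XY chains},
J.\ Stat.\ Mech.\ (2010), P04016.

\bibitem{G} S.~Ghosh,
\emph{Determinantal processes and completeness of random exponentials: the
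critical case}, Probab.\ Theory Related Fields \textbf{163} (2015).

\bibitem{GP} S.~Ghosh and Y.~Peres,
\emph{Rigidity and tolerance in point processes: Gaussian zeros and Ginibre
eigenvalues}, Duke Math.\ J.\ \textbf{166} (2017).

\bibitem{KT} M.~Katori and H.~Tanemura,
\emph{Markov property of determinantal processes with extended sine, Airy, and
Bessel kernels}, Markov Process.\ Related Fields \textbf{17} (2011).

\bibitem{Ly} R.~Lyons,
\emph{Determinantal probability measures},
Publ.\ Math.\ IH\'ES \textbf{98} (2003).

\bibitem{LO} E.~Lytvynov and G.~Olshanski,
\emph{Equilibrium Kawasaki dynamics and determinantal point processes},
J.\ Math.\ Sci.\ \textbf{190} (2013).

\bibitem{Ok} A.~Okounkov,
\emph{$SL(2)$ and $z$-measures}, in: Random Matrix Models and Their
Applications, MSRI Publ.\ \textbf{40} (2001); arXiv:math/0002135.

\bibitem{O1} G.~Olshanski,
\emph{Difference operators and determinantal point processes},
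Funct.\ Anal.\ Appl.\ \textbf{42} (2008).

\bibitem{O2} G.~Olshanski,
\emph{The quasi-invariance property for the Gamma kernel determinantal
measure}, Adv.\ Math.\ \textbf{226} (2011).

\bibitem{O3} G.~Olshanski,
\emph{Determinantal point processes and fermion quasifree states},
Comm.\ Math.\ Phys.\ \textbf{378} (2020).

\bibitem{PS} R.~Powers and E.~St{\o}rmer,
\emph{Free states of the canonical anticommutation relations},
Comm.\ Math.\ Phys.\ \textbf{16} (1970).

\bibitem{RS} M.~Reed and B.~Simon,
\emph{Methods of Modern Mathematical Physics I: Functional Analysis},
Academic Press, 1980.

\bibitem{SS} D.~Shale and W.~Stinespring,
\emph{Spinor representations of infinite orthogonal groups},
J.\ Math.\ Mech.\ \textbf{14} (1965).

\bibitem{Sp} H.~Spohn,
\emph{Interacting Brownian particles: a study of Dyson's model}, in:
Hydrodynamic Behavior and Interacting Particle Systems, Springer, 1987.

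\end{thebibliography}

\end{document}
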